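# Joining rigidity and mixing of all orders for time changes of typical Heisenberg nilflows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forni and Kanigowski proved that non-trivial time changes of three-dimensional Heisenberg nilflows of bounded type have disjoint integer rescalings, and are mixing of all orders if they are mixing. We treat almost every Heisenberg nilflow in every dimension, as well as all three-dimensional ones of bounded type. We prove that every non-trivial, sufficiently smooth time change is mixing of all orders, and that every ergodic joining of two such flows is either the product or algebraic. In particular, real rescalings of different absolute values are disjoint.

## 1. Introduction

### Setting

Let $(V,\omega)$ be a real symplectic space of dimension $2d$. The Heisenberg group is $G=V\oplus\mathbb RZ$, with product
$$g\cdot g'=g+g'+\tfrac12\omega(g,g')Z,\qquad\text{where }\omega(Z,\cdot)=0 .$$
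We identify $G$ with its Lie algebra and write $e^v$ for $v$ viewed as a group element.

Let $\Gamma$ be a lattice, $M=\Gamma\backslash G$, and $\mu$ the Haar probability measure. A non-central $X$ generates the *nilflow* $u_t(x)=xe^{tX}$. After rescaling $Z$, conjugating $\Gamma$ and conjugating the flow, we may assume that $X\in V$ and that $\Gamma$ is generated by $Z$ and a basis of a lattice $\Lambda\subset V$ on which $\omega$ is integral. Put
$$S_tF=\int_0^tF\circ u_s\,ds .$$

A *time change* is the flow $\phi_t$ generated by $X/f$, where
$$f>0,\qquad f\in W^\ell(M),\qquad \ell>3d+\tfrac12 .$$
Here $W^\ell$ is the Sobolev space, so $f\in C^2$. Dividing $X$ and $f$ by a constant, we always assume $\int f\,d\mu=1$. The flow preserves $f\mu$. It is *trivial* if $f-1$ is a coboundary for $(u_t)$. Under the condition below, measurable and continuous transfer functions give the same notion (Lemma 3).

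Choose $Y\in V$ with $\omega(X,Y)=1$, and let $E$ be the symplectic complement of $\{X,Y\}$. Define $a_N\in Sp(V)$ by
$$a_NX=X/N,\qquad a_NY=NY,\qquad a_N|_E=\mathrm{id}.$$
The group $Sp(V)$ acts on $G$ by automorphisms fixing $Z$. Call a lattice in $V$ *non-resonant* if $\omega(X,\lambda)\ne0$ for all its non-zero vectors $\lambda$.

**Definition.** The nilflow is *admissible* if:

- **(A1)** for some $\kappa>0$, $|\omega(X,\lambda)|\ge\kappa|\lambda|^{-2d}$ for all $\lambda\in\Lambda\setminus\{0\}$;
- **(A2)** for some $Y$, every vague limit of $\frac1n\sum_{m<n}\delta_{a_{4^m}\Lambda}$ is a probability measure carried by non-resonant lattices.

Both conditions depend only on the line $\mathbb RX$ and the commensurability class of $\Lambda$.

**Almost every $X$ is admissible.** Condition (A1) follows from Borel–Cantelli. Condition (A2) follows from Moore's ergodicity theorem and Birkhoff's theorem for $a_4$ acting on $Sp(V)\Lambda$.

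**For $d=1$, every $X$ of bounded type is admissible.** Bounded type means that $|y|\max(|x|,|y|)\ge\kappa$ for all non-zero $xX+yY\in\Lambda$. This inequality defines a compact set of non-resonant lattices of the given covolume, and that set is preserved by $a_N$ for $N\ge1$.

### Previous results

Mixing was proved for non-trivial time changes in a dense class by Avila, Forni and Ulcigrai [AFU] for $d=1$, and by Avila, Forni, Ravotti and Ulcigrai [AFRU] for general nilflows. Forni and Kanigowski [FK1] proved it for $d=1$, almost every $X$ and generic $f$. Whether every non-trivial smooth time change is mixing, even in the Heisenberg case, is Problem 1 of [AFRU]. Multiple mixing is Problem 4.

For $d=1$ and bounded type, Forni and Kanigowski [FK2] proved two results about non-trivial time changes:

- for $\ell>7/2$ they have the Ratner property, so mixing implies mixing of all orders;
- for $\ell>9/2$, the flows $(\phi_{pt})$ and $(\phi_{qt})$ are disjoint for distinct $p,q\in\mathbb N$.

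Dong, Kanigowski and Wei [DKW] showed that these flows are disjoint from many unipotent flows. Kanigowski and Ravotti [KR] gave a general criterion for multiple mixing, and announced a plan to apply it to the dense classes above. In June 2026, Berk and Ulcigrai [BU, §1.1] described disjointness of rescalings as open both for typical Heisenberg nilflows and in higher rank.

### New results

In the following statements, all flows are non-trivial time changes of admissible nilflows. Different flows may live on different nilmanifolds.

**Theorem A.** *Every such flow is mixing of all orders.*

**Theorem B.**

(i) *Let $\rho$ be an ergodic joining of $\phi^1$ and $\phi^2$ other than the product. Then there are a Heisenberg nilflow $(M_0,\mu_0,X)$, finite affine coverings $p_i:M_0\to M_i$ intertwining the nilflows, and a continuous $w:M_0\to\mathbb R$ such that*
$$f_1\circ p_1-f_2\circ p_2=Xw,$$
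*and $\rho$ is the image of $(f_1\circ p_1)\mu_0$ under $\zeta\mapsto(p_1\zeta,\ \phi^2_{w(\zeta)}p_2\zeta)$.*

(ii) *Every pairwise independent joining of $\phi^1,\dots,\phi^k$ is the product.*

**Corollary C.**

1. *The flows $(\phi_{pt})$ and $(\phi_{qt})$ are disjoint for all non-zero real $p,q$ with $|p|\ne|q|$.*
2. *For $F\in C(M)$ and $t\in\mathbb R$, $\frac1N\sum_{n\le N}F(\phi_{nt}x)\boldsymbol\mu(n)\to0$ uniformly in $x$, where $\boldsymbol\mu$ is the Möbius function.*
3. *Every measurable isomorphism between two such flows is an affine isomorphism followed by a continuous shift along orbits.*
4. *Suppose that $\omega$ is unimodular on $\Lambda$ and that the first Fourier mode of $f$ along the centre is not a coboundary (an open and dense condition). Then $\phi$ has minimal self-joinings of all orders.*

For $d=1$ the regularity assumption is $\ell>7/2$. Thus Theorem A and Corollary C contain the multiple mixing and disjointness results of [FK2]. To my knowledge, Theorems A and B(i) are new even for bounded type. We do not prove the Ratner property, which [FK2] expect to fail outside bounded type. Admissibility does not cover every Diophantine frequency.

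### Method and tools

We use Ratner's idea of comparing the drifts of nearby orbits [R1], as [FK2] do. We do not control every pair of nearby points. Instead, an entropy count produces many pairs at scales where renormalization has a limit. This makes the joining approximately algebraic at one scale (§4). We then pass to larger scales to make it exactly algebraic (§5).

The renormalization comes from [FF]. The limit cocycles are $L^2$ versions of the Bufetov functionals of [FK1]. Section 3 adapts the decoupling idea of [AFU] and the integration by parts of [FU]. The entropy count is in the spirit of [HS], and Lemma 9 uses the linearization idea of [DM].

We use the following classical facts.

- A nilflow with non-resonant $\Lambda$ is uniquely ergodic [AGH], and hence so are its time changes.
- The Stone–von Neumann theorem holds, and the Weil representation is strongly continuous [Fo].
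- Every ergodic invariant probability measure of a nilflow is the Haar measure on a closed orbit of a connected subgroup containing the flow. This is a special case of [R2].

## 2. Renormalization and ergodic integrals

All nilflows $(u_t)$ below are admissible, with $Y$ as in (A2). We pass to subsequences without changing notation.

### Good sequences

Call $N_j\to\infty$ *good* if $a_{N_j}\Lambda$ converges to a non-resonant lattice $\Lambda_\infty$ such that $a_L\Lambda_\infty$ does not diverge as $L\to\infty$.

**Lemma 1.** *Fix finitely many admissible nilflows. Let $n_j\to\infty$, and let $\mathcal S_j\subset\{0,\dots,n_j\}$ satisfy $|\mathcal S_j|\ge\kappa n_j$ for some $\kappa>0$. Along a subsequence there are $m_j\in\mathcal S_j$ such that $4^{m_j}$ is good for all the flows.*

*Proof.* Discard the elements below $\sqrt{n_j}$. By (A2), the measures $n_j^{-1}\sum_{m\in\mathcal S_j}\delta_{(a_{4^m}\Lambda_i)_i}$ have a non-zero limit point. Its marginals are dominated by $a_4$-invariant probability measures carried by non-resonant lattices. By Poincaré recurrence, its support contains a tuple of non-resonant recurrent lattices. Choose $m_j$ so as to converge to this tuple. ∎

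In particular, if $T_j\to\infty$ and $0<a<b$, there is a good sequence $N_j\in[T_j^a,T_j^b]$ along a subsequence.

Let $\Theta$ be the group of $\gamma\in Sp(V)$ that preserve $\Lambda$ and act trivially on $\Lambda/2\Lambda$. It preserves $\Gamma$, so it acts on $(M,\mu)$. The map $h\Theta\mapsto h\Lambda$ is proper. For a good sequence we may therefore write, along a subsequence,
$$a_{N_j}=h_j\gamma_j,\qquad \gamma_j\in\Theta,\qquad h_j\to h .$$
Put $X^j=h_j^{-1}X$ and $X^\infty=h^{-1}X$. Then
$$\gamma_j(u_{N_jt}x)=\gamma_j(x)\,e^{tX^j}.\tag{1}$$
The nilflow $u^\infty_t$ generated by $X^\infty$ is uniquely ergodic, because $h\Lambda=\Lambda_\infty$ is non-resonant.

### The Schrödinger model

Let $\pi$ be the representation of $G$ on $L^2(M)$ by right translations. Write $L^2(M)=\bigoplus_nH_n$, where $Z=2\pi in$ on $H_n$. For $n\ne0$, the space $H_n$ is a finite multiple of an irreducible representation. We have
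$$H_0^\perp\cong L^2(\mathbb R,d\theta;\mathcal K),\qquad \mathcal K=\bigoplus_{n\ne0}\mathcal K_n .$$
Here $X=d/d\theta$, $Y=2\pi in\theta$ on the $n$-th summand, and
$$\mathfrak c:=E\oplus\mathbb RZ$$
acts on $\mathcal K$ alone. Every non-central element is a translation in a model of this kind. Hence:

**(E)** *No non-central element of $G$ has an eigenvector in $H_0^\perp$.*

For $F\in W^1$, let $F^\perp$ be its component in $H_0^\perp$. By Cauchy–Schwarz,
$$\|F^\perp\|_{L^1(\mathbb R;\mathcal K)}\le C(\|F\|_2+\|YF\|_2).$$
Define $I(F)=\int_{\mathbb R}F^\perp(\theta)\,d\theta\in\mathcal K$.

**Lemma 2.** *Let $F\in W^d$ have mean zero.*

(a) *We have $\|S_tF\|_2\le C|t|^{1/2}\|F\|_{W^d}$, and $t^{-1}\|S_tF\|_2^2\to\|I(F)\|^2$ as $t\to\infty$. If $F$ is bounded, then $\big\|\sup_{|t|\le T}|S_tF|\big\|_2=O(T^{2/3})$.*

(b) *Along a subsequence of any good sequence, the limits*
$$B_t(F)=\lim_jN_j^{-1/2}(S_{N_jt}F)\circ\gamma_j^{-1}$$
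*exist in $L^2$ for all $F$ and $t$. They form cocycles over $u^\infty$, lie in $H_0^\perp$, and satisfy $\|B_t(F)-B_{t'}(F)\|_2^2=|t-t'|\,\|I(F)\|^2$.*

(c) *If $I(F)\ne0$, the distributions of $B_t(F)$, $t>0$, are not tight.*

*Proof.* The space $H_0$ is spanned by characters $\chi_\lambda=e^{2\pi i\omega(\lambda,\cdot)}$, with $\lambda$ in a lattice commensurable with $\Lambda$. For $\lambda\neq0$, (A1) gives
$$|t|^{-1}|S_t\chi_\lambda|^2\le\min\big(|t|,\ |t|^{-1}\omega(\lambda,X)^{-2}\big)\le C|\lambda|^{2d}.$$
So the $H_0$-component satisfies the first bound in (a). By dominated convergence its contribution is $o(|t|^{1/2})$.

On $H_0^\perp$, the operator $S_t$ is convolution with $1_{[-t,0]}$, taken with a sign if $t<0$. Young's inequality gives the first bound, here with only the $W^1$ norm. The operator $J_NF(\theta)=N^{1/2}F(N\theta)$ is unitary, and
$$J_NN^{-1/2}S_{Nt}F^\perp=1_{[-t,0]}*\big(NF^\perp(N\,\cdot)\big)\longrightarrow1_{[-t,0]}\otimes I(F)\quad\text{in }L^2.\tag{2}$$
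This gives the limit in (a).

For the maximal bound, restrict $t$ to a grid of spacing $T^{2/3}$, at a cost $O(T^{2/3})$. The sum of $\|S_tF\|_2^2$ over the grid is $O(T^{4/3})$.

For (b), say that a unitary $Q$ on $H_0^\perp$ *implements* $h\in Sp(V)$ if $Q\pi(g)Q^{-1}=\pi(hg)$ for all $g$. On each $H_n$, such a $Q$ is a Weil operator times an element of the unitary group of the multiplicity space, which is compact. Hence any sequence of unitaries implementing a bounded sequence in $Sp(V)$ has a subsequence converging strongly to a unitary.

The operator $C_\gamma F=F\circ\gamma^{-1}$ implements $\gamma$, and $J_N$ implements $a_N$. So $Q_j=C_{\gamma_j}J_{N_j}^{-1}$ implements $h_j^{-1}$. Assume $Q_j\to Q$. Then (2) gives
$$B_t(F)=Q\big(1_{[-t,0]}\otimes I(F)\big).$$
The cocycle identity passes to the limit by (1).

For (c), write $a_Lh=h'_L\gamma'_L$, with $\gamma'_L\in\Theta$ and $h'_L$ bounded along some sequence $L\to\infty$. Then
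$$L^{-1/2}C_{\gamma'_L}B_L(F)=C_{\gamma'_L}QJ_L^{-1}\big(1_{[-1,0]}\otimes I(F)\big).$$
The unitary on the right implements $(h'_L)^{-1}$. So a subsequence has a non-zero $L^2$ limit, which excludes tightness. ∎

**Lemma 3.** *For $F\in W^\ell$ of mean zero, the following are equivalent: $I(F)=0$; $F=Xw$ with $w$ continuous; $F$ is a measurable coboundary. Moreover, if $I(F)\ne0$ and $0\ne v\in\mathfrak c$, then $I(vF)\ne0$.*

*Proof.* Suppose $I(F)=0$. By (A1), the $H_0$-component has a transfer function in $W^{\ell-2d}(V/\Lambda)\subset C^0$. For the other component put
$$w(\theta)=\int_{-\infty}^\theta F^\perp=-\int_\theta^\infty F^\perp .$$
Hardy's inequality gives $\|Y^mw\|_2\le C_m\|Y^{m+1}F\|_2$ for $0\le m\le d+1$. The construction commutes with $\mathfrak c$, and $Xw=F^\perp$. Since $F\in W^{d+2}$, we get $w\in W^{d+1}(M)\subset C^0$.

If $F$ is a measurable coboundary, then $N^{-1/2}S_NF\to0$ in measure. So $B_1(F)=0$, and $I(F)=0$.

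If $I(vF)=0$, then $I(F)$ is fixed by $e^{\mathbb Rv}$. So is $1_{[0,1]}\otimes I(F)\in H_0^\perp$. This vector vanishes, by (E) if $v$ is non-central and by the definition of $H_0$ otherwise. ∎

**Lemma 4.** *There is $\delta=\delta(d)\in(0,1)$ such that, for Lipschitz $F$ and $T\ge1$,*
$$\Big\|T^{-1}S_TF-\int F\,d\mu\Big\|_\infty\le C\|F\|_{\rm Lip}\,T^{-\delta}.$$

*Proof.* On $H_0$ this follows from (A1) by Fejér approximation, with some exponent $\delta_0$.

Let $F\in H_n$, with $n\ne0$ and $\|F\|_{\rm Lip}\le1$. For $L\geq1$, the function $|L^{-1}S_LF|^2$ lies in $H_0$. It has Lipschitz norm $O(L)$ and mean $O(1/L)$, uniformly in $n$. Replacing $F$ by $L^{-1}S_LF$ and applying Cauchy–Schwarz gives
$$|T^{-1}S_TF|\le 2L/T+C\,(1/L+LT^{-\delta_0})^{1/2}.$$
Take $L$ to be a small power of $T$. For general $F$, use a Fejér mean along the centre whose order is a smaller power of $T$. ∎

Write $\phi_t(x)=u_{\tau(x,t)}(x)$, so that $S_{\tau(x,t)}f(x)=t$. The maps $\tau(x,\cdot)$ are uniformly bi-Lipschitz, and
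$$|\tau(x,t)-t|\le C\,|S_t(f-1)(x)|.\tag{3}$$
In particular, $\tau(x,t)/t\to1$ uniformly. Differentiating in $x$ shows that $\phi_t$ has Lipschitz constant $O(1+t^2)$.

## 3. Mixing

**Lemma 5.** *Let $F_j\to F$ in $W^d$ be real functions of mean zero, with $I(F)\ne0$. If $T_j\to\infty$, then $T_j^{-2/5}|S_{T_j}F_j|\to\infty$ in measure.*

*Proof.* Otherwise, along a subsequence, $|S_{T_j}F_j|\le CT_j^{2/5}$ on sets of measure at least $\kappa>0$. Choose a good sequence $N_j\in[T_j^{0.85},T_j^{0.9}]$, and put
$$t_j=T_j/N_j\to\infty,\qquad B^j_t=N_j^{-1/2}(S_{N_jt}F_j)\circ\gamma_j^{-1}.$$
By Lemma 2, $B^j_t\to B_t:=B_t(F)$ in $L^2$. There are sets $\mathcal A_j$ of measure at least $\kappa$ on which $B^j_{t_j}\to0$ uniformly.

Let $\lambda$ be a limit of the distributions of $(\xi,\xi e^{t_jX^j})$ on $M\times M$, where $\xi$ has distribution $\mu$. On $H_0^\perp$ we have
$$\pi(e^{t_jX^j})=Q_j\pi(e^{t_jX})Q_j^{-1}\to0\quad\text{weakly}.$$
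So $\lambda$ is invariant under central translations of the first coordinate. Put
$$m(t)=\lambda\{(\xi,\xi'):B_t(\xi)=B_t(\xi')\}.$$

The cocycle identity gives
$$B^j_t(\xi e^{t_jX^j})-B^j_t(\xi)=B^j_{t_j}(\xi e^{tX^j})-B^j_{t_j}(\xi).$$
Since both marginals are always $\mu$, the left side converges in distribution to $B_t(\xi')-B_t(\xi)$. Hence
$$\limsup_j\mu(\mathcal A_j\cap\mathcal A_je^{-tX^j})\le m(t).$$
Apply Cauchy–Schwarz to $\int_0^R1_{\mathcal A_j}(\xi e^{tX^j})\,dt$, and then Fatou's lemma. This yields
$$\frac2R\int_0^Rm(t)\,dt\ge\kappa^2\quad\text{for every }R>0.\tag{4}$$

Let $\beta^z_t(\xi)=B_t(\xi e^{zZ})-B_t(\xi)$. The invariance of $\lambda$ and Cauchy–Schwarz give
$$m(t)^2\le\int_0^1\mu\{\beta^z_t=0\}\,dz.\tag{5}$$

Fix an irrational $z$. Then $\beta^z_t=B_t(\pi(e^{zZ})F-F)$, which is not tight by Lemma 2(c). Consider the flow
$$(\xi,a)\mapsto(u^\infty_t\xi,\ a+\beta^z_t(\xi))$$
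on $M\times\mathbb R$. It has no non-zero invariant $L^2$ function. Indeed, the normalized squared modulus of such a function would define an invariant probability measure with marginal $\mu$. Then $\beta^z_t$ would be a difference of two variables with a fixed distribution, and so would be tight.

The mean ergodic theorem, applied to $1_{M\times[0,1]}$, now gives
$$\frac1R\int_0^R\mu\{\beta^z_t=0\}\,dt\to0 .$$
Integrating in $z$ and using (5) contradicts (4). ∎

**Proposition 6.** *Every non-trivial time change is mixing.*

*Proof.* Let $t\to\infty$, and put $\psi(x)=S_{\tau(x,t)}(Zf)(x)$. Differentiating $S_\tau f=t$ along $Z$ gives $Z\tau=-\psi/(f\circ\phi_t)$. Hence, for $w\in C^1$,
$$Z(w\circ\phi_t)=(Zw)\circ\phi_t-\psi\cdot(Xw/f)\circ\phi_t,$$
$$Z\psi=S_\tau(Z^2f)-\psi\cdot(Zf/f)\circ\phi_t .$$
By (3) and Lemma 2(a), the $L^2$ norms of $\tau-t$, $\psi$ and $Z\psi$ are $O(t^{1/2})$.

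The difference $\psi-S_t(Zf)$ is an integral of $Zf$ over an orbit segment of length $|\tau-t|$ starting at $u_tx$. By the maximal bound in Lemma 2(a), it is $O(t^{1/3})$ in probability. Lemmas 3 and 5 therefore give $t^{-1/3}|\psi|\to\infty$ in measure.

Let $\chi(a)=a/(a^2+t^{2/3})$, so that $|\chi|\le t^{-1/3}$ and $|\chi'|\le t^{-2/3}$. For $H\in C^1$, integration by parts gives
$$\int H\,\psi\chi(\psi)\,(Xw/f)\circ\phi_t\,d\mu=\int H\chi(\psi)\,(Zw)\circ\phi_t\,d\mu+\int Z\big(H\chi(\psi)\big)\,w\circ\phi_t\,d\mu .$$
The right side is $O(t^{-1/6})$. Also $\psi\chi(\psi)$ is bounded and tends to $1$ in measure. Thus $\int H\,(Xw/f)\circ\phi_t\,d\mu\to0$.

By the mean ergodic theorem, the functions $Xw/f$ are dense in the mean-zero subspace of $L^2(f\mu)$. ∎

## 4. Renormalized joinings

Let $\phi^1,\dots,\phi^k$, $k\ge2$, be non-trivial time changes. Maps without a flow index act coordinatewise on $\prod M_i$. For $\mathbf s\in\mathbb R^k$, write $\phi_{\mathbf s}=\prod\phi^i_{s_i}$. The *stabilizer* of a joining $\rho$ is the group of $\mathbf s$ for which $\phi_{\mathbf s}$ preserves $\rho$. It contains the diagonal.

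**Lemma 7.** *If every proper marginal of $\rho$ is a product measure and $\rho$ is not, then the stabilizer is the diagonal.*

*Proof.* Otherwise it contains some $\mathbf s\ne0$ with $s_1=0$. By Proposition 6, $\phi_{\mathbf s}$ is ergodic on the product of the coordinates with $s_i\ne0$. It is the identity on the others. An ergodic map is disjoint from an identity, so $\rho$ is the product. ∎

A *correspondence* is a set
$$\Sigma(A,r)=\{(\Gamma_1g,\ \Gamma_2\,r\,A(g)):g\in G_1\},$$
where $A:G_1\to G_2$ is an isomorphism with $A(\mathbb Q\Lambda_1)=\mathbb Q\Lambda_2$, and $r\in\mathbb Q\Lambda_2$. There are countably many. For $c\in G_2$, put $\Sigma c=\{(\xi_1,\xi_2c):\xi\in\Sigma\}$.

**Proposition 8.** *Let $\rho$ be an ergodic joining whose stabilizer is the diagonal. There is a set $\mathcal S\subset\mathbb N$ of positive lower density with the following property.*

*Let $N_j=4^{m_j}$, with $m_j\in\mathcal S$, be good for all the flows. Along a subsequence, $(\gamma_j)_*\rho$ converges to a measure $\tilde\rho$ whose marginal on $M_1\times M_2$ gives positive mass to some $\Sigma(A,r)c$, where*
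$$AX_1^\infty=X_2^\infty,\qquad\omega(c,X_2^\infty)=0.\tag{6}$$

*Proof.* By (1) and (3), any such limit $\tilde\rho$ is invariant under $u^\infty$. By unique ergodicity, its ergodic components have marginals $\mu_i$. Steps 1 and 2 apply to any good sequence. The set $\mathcal S$ is defined in Step 3.

**Step 1: the drift of one flow.** Let $\mathfrak l=\mathbb RY\oplus\mathfrak c$. For $v=yY+v_0\in\mathfrak l$, put
$$U_tv=v-tyZ,\qquad \delta_Nv=N^{-3/2}yY+N^{-1/2}v_0 .$$
Then $e^ve^{tX}=e^{tX}e^{U_tv}$. Taylor's formula gives
$$S_{Nt}f(xe^{\delta_Nv})-S_{Nt}f(x)=N^{-1/2}\int_0^{Nt}\big((v_0-\tfrac sNyZ)f\big)(u_sx)\,ds+o(1),\tag{7}$$
uniformly in $x$ and in bounded $v,t$. To check the error term, note that the first-order $Y$-term is $O(N^{-1/2})$. The second-order terms are ergodic averages of mean-zero continuous functions, with polynomial weights in $s/N$. They tend to zero by unique ergodicity. The remainder is $N\cdot o(1/N)$.

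Let $D^j(\xi,v)(t)$ be the main term of (7) for $N=N_j$ and $x=\gamma_j^{-1}\xi$. By Lemma 2 and integration by parts, $D^j(\cdot,v)$ converges in each $L^2(M\times[-R,R])$ to
$$D(\cdot,v)(t)=B_t(v_0f)-y\Big(tB_t(Zf)-\int_0^tB_s(Zf)\,ds\Big).$$
Along a subsequence, the linear maps $D^j(\xi,\cdot):\mathfrak l\to L^2_{\rm loc}(\mathbb R)$ converge for almost every $\xi$. By Egorov's theorem they converge uniformly on compact sets $\Omega$ of measure arbitrarily close to one. The limit is continuous on such sets.

For each $s$, the identity
$$D(u^\infty_s\xi,U_sv)(t)=D(\xi,v)(t+s)+\text{const}\tag{8}$$
holds almost everywhere, because the corresponding identity holds for $D^j$.

We will twice use the following observation.

> Suppose that a measurable family of subspaces satisfies $\mathcal R(u^\infty_s\xi)=U_s\mathcal R(\xi)$ almost everywhere for an ergodic measure. Then it is almost everywhere equal to a single $U$-invariant subspace.

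Indeed, the distribution of $\mathcal R$ is $U$-invariant. Unipotent orbits in a Grassmannian converge, so by Poincaré recurrence this distribution is carried by fixed points. Ergodicity then makes $\mathcal R$ constant.

Apply this to the kernel of $D(\xi,\cdot)$ modulo constants. If that kernel were non-zero, it would contain a $U$-fixed vector $0\ne v\in\mathfrak c$ independent of $\xi$. Then $B_t(vf)$ would not depend on $t$, contrary to Lemmas 2(b) and 3. Thus
$$D(\xi,\cdot)\text{ is injective modulo constants, for almost every }\xi.\tag{9}$$

Now let $\mathfrak l=\bigoplus\mathfrak l_i$ and $\Omega=\prod\Omega_i$. Define
$$\mathcal R(\xi)=\{v\in\mathfrak l:\ D_1(\xi_1,v_1)=\dots=D_k(\xi_k,v_k)\text{ modulo constants}\}.$$
By (9), $\mathcal R(\xi)$ projects injectively to each $\mathfrak l_i$ for $\tilde\rho$-almost every $\xi$. So $\dim\mathcal R(\xi)\le2d$, where $d=d_1$.

**Step 2: nearby generic points have equal drifts.** Choose compact sets $K_l$ of $\rho$-generic points with $\rho(K_l)\to1$. By Egorov's theorem there is a set $K$ of positive measure on which, for every $l$, the frequency of visits to $K_l$ during $[-T,T]$ converges uniformly to $\rho(K_l)$.

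*Claim.* Suppose that $x_j,x_j'\in K$ and
$$x_j'=\phi_{\mathbf s_j}(x_je^{\delta_{N_j}v_j}),\qquad \mathbf s_j\text{ bounded},\qquad v_j\to v,\qquad\Omega\ni\gamma_jx_j\to\xi .$$
Then $v\in\mathcal R(\xi)$.

To prove this, assume $\mathbf s_j\to\mathbf s$. In each coordinate put
$$\mathbf d_j(t)=S_\tau f(x_je^{\delta_{N_j}v_j})-S_\tau f(x_j),\qquad\tau=\tau(x_j,N_jt).$$
Then
$$\phi_{N_jt}x'_j=\phi_{\mathbf s_j-\mathbf d_j(t)}\big((\phi_{N_jt}x_j)\,e^{O(N_j^{-1/2})}\big).\tag{10}$$
The maps $t\mapsto\tau(x_j,N_jt)/N_j$ are uniformly bi-Lipschitz and converge to the identity. So (7) gives $\mathbf d_j\to\mathbf d:=(D_i(\xi_i,v_i))_i$ in $L^2_{\rm loc}$. We may assume convergence almost everywhere.

Fix $R$ and $l$. For a fraction at least $2\rho(K_l)-1$ of $t\in[-R,R]$, both $\phi_{N_jt}x_j$ and $\phi_{N_jt}x_j'$ lie in $K_l$ for infinitely many $j$. For almost every such $t$, a limit in (10) gives a $\rho$-generic point whose image under $\phi_{\mathbf s-\mathbf d(t)}$ is $\rho$-generic. Hence $\mathbf s-\mathbf d(t)$ stabilizes $\rho$, and so is diagonal. Letting $l,R\to\infty$ proves the claim.

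**Step 3: many nearby points at many scales.** Shrink $K$ so that it lies in a small chart
$$(w,\mathbf s)\mapsto x_0\,e^w\,(e^{s_iX_i})_i,\qquad w\in\mathfrak l,\ \mathbf s\in\mathbb R^k .$$
Partition $\mathfrak l$ into *level-$m$ cells*. These are grid boxes of side $8^{-m}$ in the $Y_i$-coordinates and $2^{-m}$ in the others. They induce partitions of $K$. Let $\mathsf H_m$ be the entropy in bits at level $m$ for $\rho_K=\rho(\cdot\mid K)$.

The first marginal of $\rho$ has bounded density, so each cell has mass $O(2^{-(2d+2)m})$. Thus
$$\mathsf H_m\ge(2d+2)m-O(1).$$

Fix a large integer $k_0$, specified in Step 4. Call a level-$m$ cell *rich* if at least $2^{(2d+1)k_0}$ of its level-$(m+k_0)$ subcells meet $K$. Let $\alpha_m$ be the $\rho_K$-mass of the rich cells, and let $2^{k_1}$ be the number of children of a cell. Then
$$\mathsf H_{m+k_0}-\mathsf H_m\le(2d+1)k_0+k_1k_0\,\alpha_m .$$
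Summing over $m<n$ gives $\sum_{m<n}\alpha_m\ge n/k_1-O(1)$. Therefore
$$\mathcal S=\{m:\alpha_m\ge1/(2k_1)\}$$
has positive lower density.

**Step 4: a relation between the limit cocycles.** Let $m_j\in\mathcal S$. Since $\gamma_j$ preserves each $\mu_i$, we can choose $\Omega$ so large that the sets
$$\mathcal A_j=\{x\in K:\ \gamma_jx\in\Omega\text{ and the level-}m_j\text{ cell of }x\text{ is rich}\}$$
have measure bounded below. By the portmanteau theorem, the set
$$\mathcal Z=\bigcap_J\overline{\bigcup_{j\ge J}\gamma_j\mathcal A_j}$$
has positive $\tilde\rho$-measure.

Let $x,x'\in K$ have chart coordinates $w,w'$ in the same level-$m$ cell, and let $N=4^m$. The group law gives
$$x'=\phi_{\mathbf s'}(xe^{\delta_Nv}),\qquad v=L_{x,N}\,\delta_N^{-1}(w'-w),$$
with $\mathbf s'$ bounded. The linear map $L_{x,N}$ only adds bounded multiples of the $E_i$- and $Y_i$-coordinates to the $Z_i$-coordinates.

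Let $\xi\in\mathcal Z$, and write $\xi=\lim\gamma_jx_j$ along a subsequence, with $x_j\in\mathcal A_j$. Choose one point of $K$ in each of $2^{(2d+1)k_0}$ subcells of the cell of $x_j$. Rescale that cell to the unit cube and pass to limits. Let $L=\lim L_{x_j,N_j}$. By the Claim, some translate of $L^{-1}\mathcal R(\xi)$ meets at least $2^{(2d+1)k_0}$ closed level-$k_0$ cells of the cube.

An affine subspace of dimension at most $2d$ on which all $Y_i$-coordinates are constant meets at most $C2^{2dk_0}$ such cells. Here $C$ depends only on $\dim\mathfrak l$. Fix $k_0$ with $2^{k_0}>C$. Then, for almost every $\xi\in\mathcal Z$, the space $\mathcal R(\xi)$ contains a vector $v$ whose $Y_i$-coordinates $y_i$ are not all zero.

By (8) and the observation in Step 1, $\mathcal R$ is constant and $U$-invariant on each ergodic component $\eta$ of $\tilde\rho$. For a set of components of positive measure, it therefore contains
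$$v-U_1v=(y_iZ_i)_i\ne0 .$$
By (9), all $y_i$ are non-zero.

For such $\eta$, the function $y_1B_t(Zf_1)(\xi_1)-y_2B_t(Zf_2)(\xi_2)$ is almost everywhere independent of $t$. It is $L^2(\eta)$-continuous in $t$ and vanishes at $t=0$. Putting $b_i=B_1(Zf_i)$, we obtain
$$y_1b_1(\xi_1)=y_2b_2(\xi_2)\quad\eta\text{-a.e.},\qquad 0\ne b_i\in H_0^\perp.\tag{11}$$

**Step 5: these components are translates of correspondences.** The marginal of $\eta$ on $M_1\times M_2$ is Haar measure on a closed orbit of a connected group. The Lie algebra $\mathfrak h$ of this group contains $(X_1^\infty,X_2^\infty)$ and surjects onto both factors.

The intersection of $\mathfrak h$ with either factor is an ideal of that factor. If it is non-zero, it contains the centre. Then (11) makes $b_i$ invariant under the centre, which is impossible. So $\mathfrak h$ is the graph of an isomorphism.

The orbit therefore has the form $\{(\Gamma_1g,\Gamma_2A'(g)c')\}$ for an isomorphism $A'$. Since the orbit is compact, $A'\Gamma_1$ and $\Gamma_2$ are commensurable. So $A'$ is rational, and it factors as $\mathrm{Ad}(r)\circ A$ with $(A,r)$ as in the definition of a correspondence. The orbit is thus $\Sigma(A,r)c$ for some $c$. Its invariance under the flow gives (6).

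Suppose that $c$ and $c''$ both occur with the same $(A,r)$. By (11), $b_2$ is an eigenvector of $c^{-1}c''$ with a real eigenvalue. By (E), $c^{-1}c''$ is central. The eigenvalue is $\pm1$, so $c^{-1}c''\in\mathbb QZ$.

Hence only countably many sets $\Sigma(A,r)c$ occur, and one of them has positive mass. ∎

**Proof of Theorem B(ii).** Induct on $k$. Products of mixing flows are ergodic, so the ergodic components of a pairwise independent joining are pairwise independent. We may thus assume that $\rho$ is ergodic and that its proper marginals are products.

If $\rho$ is not the product, Lemma 7 and Proposition 8 apply, and Lemma 1 supplies a good sequence. But the marginal of $(\gamma_j)_*\rho$ on $M_1\times M_2$ is at most $C\mu_1\otimes\mu_2$. Its limit cannot give positive mass to a translate of a correspondence. ∎

**Proof of Theorem A.** Let $x$ have distribution $f\mu$. By Proposition 6, any limit of the distributions of $(\phi_{t_1}x,\dots,\phi_{t_k}x)$, as all $|t_i-t_{i'}|\to\infty$ for $i\ne i'$, is a pairwise independent joining. By Theorem B(ii) it is the product. ∎

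## 5. Proof of Theorem B(i)

Let $\rho$ be an ergodic non-product joining of $\phi^1$ and $\phi^2$. By Lemma 7, Proposition 8 applies. In this section $X,Y,\mathfrak c,a_N,h_j$ refer to the second flow.

We need an elementary recurrence bound.

**(R)** *For any measurable $\mathcal E$ and any $T,\kappa>0$, the points of $\mathcal E$ that spend less than a fraction $\kappa$ of $[-T,T]$ in $\mathcal E$ form a set of measure at most $2\kappa$.*

Indeed, every orbit segment of length $T$ spends time at most $2\kappa T$ in that set. Integrating gives the bound.

### 5.1 Passing to larger scales

Take $N_j$ and $\Sigma=\Sigma(A,r)$ from Proposition 8. Put
$$\Sigma_j=\gamma_j^{-1}\Sigma=\Sigma(A_j,r_j),\qquad\Delta_j=X-A_jX_1 .$$
Here $A_j=(\gamma_j^{(2)})^{-1}A\gamma_j^{(1)}$ has norm $O(N_j^2)$. Both $A_j$ and $r_j$ have bounded denominators.

If $x\in\Sigma_jg$, we call $g$ a *displacement* of $x$. The point $(u_{t_1}x_1,u_{t_2}x_2)$ then has displacement
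$$e^{-t_1(X-\Delta_j)}\,g\,e^{t_2X}.\tag{12}$$

Say that sets $\mathcal E_j$, with chosen displacements $g_j(x)$, *fit at scale* $T_j\to\infty$ if:

- $\liminf\rho(\mathcal E_j)>0$, and the lattices $a_{T_j}\Lambda_2$ stay in a compact set;
- $T_ja_{T_j}\Delta_j\to0$;
- $a_{T_j}g_j\to c$ uniformly on $\mathcal E_j$, for some $c$ with $\omega(c,X)=0$.

Proposition 8 gives sets that fit at scale $N_j$. To see this, pull back by $\gamma_j$ slowly shrinking neighbourhoods of the set of positive mass, and use $a_{N_j}=h_j\gamma_j^{(2)}$ and (6). In particular,
$$N_ja_{N_j}\Delta_j=h_j(X_2^j-AX_1^j)\to0 .$$
For these sets, $|g_j|=O(N_j)$.

Given a fit at scale $T_j$, define the open tubes
$$\mathcal T_j(\varepsilon)=\bigcup\{\Sigma_jg:\ |a_{T_j}g-c|<\varepsilon\}.$$

**(U)** *For some $\varepsilon_0>0$ independent of $j$, a point of $\mathcal T_j(\varepsilon_0)$ has only one displacement with $|a_{T_j}g-c|<\varepsilon_0$.*

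Indeed, let $g,g'$ be two such displacements. Then $gg'^{-1}$ is conjugate to an element of $\Gamma_2\,r_jA_j(\Gamma_1)r_j^{-1}$. This set lies in $q^{-1}(\Lambda_2\oplus\mathbb ZZ)$ for a fixed $q$. Since $a_{T_j}\Lambda_2$ has no short vectors, the $V$-component of $gg'^{-1}$ vanishes. So $gg'^{-1}$ is a small element of $q^{-1}\mathbb ZZ$, and is trivial.

**Lemma 9.** *Suppose that the sets $\mathcal E_j$ fit at scale $T_j$. Let $T_j'\in[T_j^{1.3},T_j^{1.4}]$ be good for the second flow. After removing sets of measure $o(1)$, the $\mathcal E_j$ fit at scale $T'_j$, with the same displacements and with $c$ replaced by its $\mathfrak c$-component. Moreover $|\Delta_j|=o(T_j^{-0.3})$.*

*Proof.* We drop the index $j$. By (3) and Lemma 2(a), outside a set of measure $o(1)$ we have
$$|\tau_i(x_i,t)-t|\le T^{0.95}\quad\text{for }|t|\le T',\ i=1,2 .$$
By (12), there is $\varepsilon=\varepsilon_j\to0$ such that, for these $x$ and $t$,
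$$\phi_tx\in\mathcal E\ \Longrightarrow\ u_tx\in\mathcal T(\varepsilon).$$
By (R), for all $x\in\mathcal E$ outside a set of measure $o(1)$, the orbit $u_tx$ therefore spends a fraction at least $\varepsilon^{1/5}$ of $[-T',T']$ in $\mathcal T(\varepsilon)$. Fix such an $x$.

Let $J$ be a component of $\{t\in[-T',T']:u_tx\in\mathcal T(\sqrt\varepsilon)\}$. By (U) and (12), the displacement $g(t)$ is a polynomial of degree at most two on $J$. If $J$ is not the whole interval, then $|a_Tg(t)-c|$ reaches $\sqrt\varepsilon$ at an endpoint. By Lagrange interpolation, it is less than $\varepsilon$ on only a fraction $O(\varepsilon^{1/4})$ of $J$. Summing over the components would contradict the lower bound $\varepsilon^{1/5}$.

So $|a_Tg(t)-c|<\sqrt\varepsilon$ for all $|t|\le T'$. With $g=g_j(x)$, formula (12) reads
$$g(t)=g+t\Delta+\Big(t\,\omega(g,X)-\tfrac t2\omega(g,\Delta)+\tfrac{t^2}2\omega(\Delta,X)\Big)Z .$$
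The $V$-component gives $T'a_T\Delta\to0$. Consequently $T'\omega(g,\Delta)=\omega(a_Tg,T'a_T\Delta)\to0$. The central component then gives
$$T'\omega(g,X)\to0,\qquad T'^2\omega(\Delta,X)\to0 .$$

These limits are uniform in $x$. They show that $T'a_{T'}\Delta\to0$ and that the $Y$-component of $a_{T'}g$ tends to zero. The $X$-component of $a_{T'}g$ is $O(T/T')$, and its $\mathfrak c$-component equals that of $a_Tg$. Finally,
$$|\Delta|\le CT|a_T\Delta|=o(T/T').\qquad∎$$

Apply Lemmas 1 and 9 finitely many times. For any prescribed $P$ we obtain, along a subsequence, sets $\mathcal E_j$ that fit at a scale $T_j$ with
$$T_j\ge N_j^P,\qquad|\Delta_j|\le N_j^{-P},\qquad|g_j|=O(N_j),\qquad c\in\mathfrak c.\tag{13}$$

### 5.2 The frequencies agree exactly

The *height* of a rational linear map $V_1\to V_2$ is the maximum of its norm and its common denominator. Put $C_0=6d+2$. By (A1), distinct maps $A',A''$ of height at most $H$ satisfy
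$$|A'X_1-A''X_1|\ge\kappa H^{-C_0}.\tag{14}$$

Let $H_n=4^{3n}$. We claim that for every large $n$ there is $A^{(n)}$ of height at most $H_n$ with
$$|A^{(n)}X_1-X|\le H_n^{-C_0-1}.$$
Suppose this fails along a sequence $n_j$. Since $\mathcal S$ has positive lower density, there is $\kappa'>0$ such that $\mathcal S\cap[\kappa'n_j,n_j]$ has at least $\kappa'n_j$ elements for large $j$. Use Lemma 1 to choose $m_j$ in this set, and apply (13) with $P\ge3(C_0+1)/\kappa'$. The maps $A_j$ contradict the assumed failure.

By (14), $A^{(n+1)}=A^{(n)}$ for large $n$. The common value $A_*$ satisfies $A_*X_1=X$. Applying (14) again, whenever (13) holds with $P>2C_0$, we have $A_j=A_*$ and $\Delta_j=0$ for large $j$.

### 5.3 The time changes are cohomologous

Let $\delta$ be as in Lemma 4. Writing $N=N_j$ and $T=T_j$, put
$$L'=N^{3/\delta},\qquad L=(L')^{10}.$$
Use (13) with $P>2C_0$ so large that $T\ge L^{5/\delta}$.

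Only finitely many cosets $\Gamma_2r_j$ occur, so we may assume that $\Sigma_j=\Sigma(A_*,r_*)$ is constant. Define
$$\Gamma_0=A_*\Gamma_1\cap r_*^{-1}\Gamma_2r_*,\qquad M_0=\Gamma_0\backslash G_2,$$
$$p_1(\Gamma_0g)=\Gamma_1A_*^{-1}g,\qquad p_2(\Gamma_0g)=\Gamma_2\,r_*\,g\,c.\tag{15}$$
These finite coverings intertwine the nilflows, and the nilflow on $M_0$ is admissible. We lift $f_i$ and $\phi^i$ to $M_0$ without changing notation. By Lemma 2(a), $I(f_2)\ne0$ on $M_0$ as well.

By (13), each $x\in\mathcal E_j$ can be written as
$$x=\big(p_1\zeta,\ p_2(\zeta\,e^{v+yY}e^{bX})\big),\qquad v\in\mathfrak c,\quad v=o(1),\quad y=o(1/T),\quad b=O(N).\tag{16}$$
By (R) and Egorov's theorem, we can choose $x_j\in\mathcal E_j$ with two properties:

- its orbit spends a fixed positive fraction of $[-\sqrt T,\sqrt T]$ in $\mathcal E_j$;
- its empirical measure over $[0,L']$ tends to $\rho$.

Let $\zeta_j,v_j,y_j,b_j$ be its data in (16), and put
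$$\Phi_j=f_1-f_2(\cdot\,e^{v_j}).$$

Suppose that $|t|\le\sqrt T$ and $\phi_tx_j\in\mathcal E_j$. Let $\tau_1,\tau_2$ be the corresponding nilflow times. By (12) and (U),
$$g_j(\phi_tx_j)=e^{-\tau_1X}g_j(x_j)e^{\tau_2X}.$$
Both displacements are $O(N)$, so $\tau_1-\tau_2=O(N)$. Also
$$S_{\tau_1}f_1(\zeta_j)=t=S_{\tau_2}f_2(\zeta_je^{v_j+y_jY}e^{b_jX}).$$
Removing $y_j$ changes the right side by $O(|y_j|T)=o(1)$. Hence
$$S_{\tau_1}\Phi_j(\zeta_j)=O(N).$$

This bound holds for a set of times $\tau_1$ of measure at least $\kappa\sqrt T$ inside an interval of length $O(\sqrt T)$. Among boundedly many translates of this set by multiples of $L$, two overlap in measure at least $\kappa'\sqrt T$. So for some $L_j\in[L,CL]$, we have $|S_{L_j}\Phi_j|\le CN$ on a fixed positive fraction of an orbit segment of length comparable to $\sqrt T$.

The function $S_{L_j}\Phi_j$ has Lipschitz constant $O(L^2)=o(T^{\delta/2})$. Applying Lemma 4 to a cutoff function of $S_{L_j}\Phi_j/N$ gives
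$$\liminf_j\ \mu_0\{|S_{L_j}\Phi_j|\le 2CN\}>0.\tag{17}$$
Now $\Phi_j\to f_1-f_2$ in $W^d$, and $N\le L^{2/5}$. Lemma 5 forces $I(f_1-f_2)=0$. By Lemma 3,
$$f_1-f_2=Xw\quad\text{with }w\text{ continuous}.\tag{18}$$

### 5.4 The joining is algebraic

We first show that
$$|v_j|\le NL^{-2/5}\quad\text{for large }j.\tag{19}$$
Otherwise, pass to a subsequence on which this fails and $v_j/|v_j|\to\hat v$. The functions
$$F_j=\frac{f_2(\cdot\,e^{v_j})-f_2}{|v_j|}$$
converge in $W^d$ to $\hat vf_2$, and $I(\hat vf_2)\ne0$ by Lemma 3. By (17) and (18), $|S_{L_j}F_j|=O(L^{2/5})$ on sets of measure bounded below. This contradicts Lemma 5.

For $s\in\mathbb R$, put
$$\Psi_s(\zeta)=(p_1\zeta,\ \phi^2_{s+w(\zeta)}p_2\zeta),\qquad\rho_s=(\Psi_s)_*(f_1\mu_0).$$
By (18), $\Psi_s$ intertwines $\phi^1_t$ with $\phi^1_t\times\phi^2_t$. By unique ergodicity, $\rho_s$ is a joining. Also $\rho_s=(\mathrm{id}\times\phi^2_s)_*\rho_0$.

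By (16) and (19), $x_j$ is within $O(NL^{-2/5}+N/T)=o((L')^{-2})$ of the point
$$(p_1\zeta_j,\ p_2u_{b_j}\zeta_j)=\Psi_{s_j}(\zeta_j),\qquad s_j=O(N).$$
Since $\phi_t$ has Lipschitz constant $O(1+t^2)$, the empirical measures of $\Psi_{s_j}(\zeta_j)$ over $[0,L']$ also tend to $\rho$.

Let $F$ be Lipschitz on $M_1\times M_2$. Replace $w$ by a smooth uniform approximation. This shows that $F\circ\Psi_{s_j}$ is uniformly within $\varepsilon$ of a function of Lipschitz norm $O_\varepsilon(N^2)$. Lemma 4 applies to $\phi^1$ through the identity $\int_0^tH\circ\phi^1_s\,ds=S_\tau(Hf_1)$. Since $N^2(L')^{-\delta}\to0$, the empirical averages of $F$ differ from $\int F\,d\rho_{s_j}$ by $o(1)$. Hence
$$\rho_{s_j}\to\rho .$$

If $|s_j|\to\infty$, mixing of $\phi^2$ would make this limit the product measure. So a subsequence of $s_j$ converges to some $s$, and $\rho=\rho_s$. Replacing $w$ by $w+s$ proves Theorem B(i). ∎

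## 6. Proof of Corollary C

**(1)** By Lemmas 2 and 3,
$$\sigma^2(\phi):=\lim_{t\to\infty}t^{-1}\|S_t(f-1)\|_2^2\in(0,\infty).$$
This number is unchanged by lifting to a finite cover or adding a continuous coboundary. By Theorem B(i), flows that are not disjoint have the same value of $\sigma^2$.

The flow $(\phi_{pt})$ is generated by $pX/f$, and $pX$ is admissible. Its value of $\sigma^2$ is $\sigma^2(\phi)/|p|$. So $(\phi_{pt})$ and $(\phi_{qt})$ are disjoint when $|p|\ne|q|$.

**(2)** By the prime number theorem, we may assume $t\ne0$ and $\int Ff\,d\mu=0$. For distinct primes $p,q$, the flow $(\phi_{ps}\times\phi_{qs})$ is mixing, and it is uniquely ergodic by (1).

Its time-$t$ map is then uniquely ergodic too. Indeed, averaging any invariant measure of that map over $s\in[0,t]$ gives the product measure, which is ergodic for the map. Hence
$$\frac1N\sum_{n\le N}F(\phi_{pnt}x)\overline{F(\phi_{qnt}x)}\to0\quad\text{uniformly in }x .$$

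The Kátai–Bourgain–Sarnak–Ziegler criterion [Ka, BSZ] says that a bounded sequence $(c_n)$ is orthogonal to $\boldsymbol\mu$ if $\frac1N\sum_{n\le N}c_{pn}\overline{c_{qn}}\to0$ for all distinct primes $p,q$. It uses only finitely many primes for any given accuracy, so the conclusion is uniform in $x$.

**(3)** The map $(p_1,p_2)$ in (15) is injective. Two points in one fibre of $p_1$ have $p_2$-images whose projections to $V_2/\Lambda_2$ differ by a torsion element. By (A1), these images lie on the same orbit only if they coincide. The same holds with the indices exchanged.

So if $\rho$ is the graph of an isomorphism, both coverings have degree one. The isomorphism is then $p_2p_1^{-1}$ followed by a continuous shift along orbits.

**(4)** Consider an ergodic non-product self-joining. By (14), $A_*=\mathrm{id}$. Let $f^{(1)}$ be the component of $f$ in $H_1$, and put
$$\beta=1_{[0,1]}\otimes I(f^{(1)})\in H_1\setminus\{0\}.$$
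On functions with $ZF=2\pi iF$, the operation $F\mapsto1_{[0,1]}\otimes I(F)$ equals
$$F\mapsto\lim_{T\to\infty}1_{[0,1]}\Big(\frac{Y}{2\pi i}\Big)\int_{-T}^TF\circ u_t\,dt .$$
It kills coboundaries. It also commutes with pullback by the maps (15), since they intertwine the flows of $X$, $Y$ and $Z$. So (18) gives
$$\beta(\Gamma g)=\beta(\Gamma r_*gc)\quad\text{for almost every }g .$$

Replace $g$ by $\gamma g$, with $\gamma\in\Gamma$. This multiplies the right side by $e^{2\pi i\omega(r_*,\gamma)}$, so $\omega(r_*,\Lambda)\subset\mathbb Z$. By unimodularity, $r_*\in\Lambda$. After absorbing a central element into $c$, we may take $r_*$ to be the identity.

Then $\beta$ is fixed by $c$. By (E), $c\in\mathbb ZZ$. Hence $p_1=p_2$, the function $w$ is constant, and the joining is the graph of some $\phi_s$. Together with Theorem B(ii), this gives minimal self-joinings of all orders. ∎
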